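\documentclass[11pt, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Up}{\Upsilon}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\G}{G}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title{Irrationality of cyclic covers and their branch divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

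\begin{abstract}
Given a Fano variety $Y$ with simple nonzero quantum spectrum, we consider a smooth variety $X$ which is either a divisor of degree $e$ in $Y$ or a cyclic cover of $Y$ ramified over such a divisor. We prove that $X$ is irrational if its index is less than $e$, subject to a divisibility condition. The result applies to every smooth $X$ of dimension three or at least five. In particular, in these dimensions cyclic covers of $Y$ with Calabi--Yau branch divisor are never rational. Examples include hypersurfaces in Grassmannians, double covers of flag varieties and of toric varieties, and special Gushel--Mukai threefolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth Fano variety with a very ample line bundle $\cO_Y(1)$ such that $\omega_Y=\cO_Y(-m)$. We say $Y$ has \emph{simple nonzero spectrum} if, for some nonzero values of the Novikov parameters, small quantum multiplication by $c_1(Y)$ on $\rH^*(Y,\bC)$ has distinct nonzero eigenvalues. In the dictionary of Kuznetsov and Smirnov~\cite{KS}, the absence of the eigenvalue zero corresponds to the existence of a rectangular Lefschetz decomposition of the derived category.

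Let $Z\in|\cO_Y(e)|$ be a smooth divisor. We let $X$ be either
\begin{enumerate}
\item[(a)] the cyclic cover of $Y$ of degree $n\ge2$ ramified over $Z$, where $e=nd$; or
\item[(b)] the divisor $Z$ itself, in which case we set $d=0$.
\end{enumerate}
Thus $\omega_X=\cO_X(-\iota)$ with $\iota=m-e+d$. Put $N=\dim X$. In the presence of a rectangular Lefschetz decomposition, Kuznetsov and Perry~\cite{KP} attach to $X$ a distinguished component $\cA_X$ of its derived category. A principal reason for studying these components is the expectation that they obstruct rationality when their dimension exceeds $N-2$; see~\cite{KP2}. For divisors and double covers the fractional Calabi--Yau dimension of $\cA_X$ is $N-2\iota/e$~\cite{K}, so the expected range of irrationality is $\iota<e$. We prove the following.

\begin{theorem}\label{main}
Let $Y$ have simple nonzero spectrum, and let $X$ be as above, with $N\ge3$ and $0<\iota<e$. Assume that
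\begin{equation}\label{divisibility}
\text{$\iota$ does not divide $e$,}\qquad\text{or}\qquad\text{$X$ is a cyclic cover and $\iota$ divides $d$.}
\end{equation}
If $N=4$, assume also that all rational Hodge classes on $X$ are pulled back from $Y$. Then $X$ is not rational.
\end{theorem}

If $\iota\le0$, then $X$ is not even uniruled. For $N\ne4$ the theorem makes no genericity assumption on $Z$. We record two special cases. The first, for $n=2$, is the situation of the ``noncommutative Enriques surfaces'' of~\cite{KP} and their higher-dimensional analogues.

\begin{corollary}\label{cor-cy}
Let $Y$ have simple nonzero spectrum and dimension three or at least five, and let $\omega_Y^{-1}=L^n$ with $L$ very ample and $n\ge2$. Then every degree $n$ cyclic cover of $Y$ ramified over a smooth anticanonical divisor is irrational.
\end{corollary}

\begin{corollary}\label{cor-gr}
Let $p$ be a prime and $2\le k\le p-2$. Every smooth hypersurface in $\G(k,p)$ of degree $e>p/2$, $e\neq p-1$, is irrational.
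\end{corollary}

\begin{remark}
The theorem falls short of the full expectation. We do not treat the indices excluded by~\eqref{divisibility}, nor fourfolds with additional Hodge classes. We make no claim about stable rationality.
\end{remark}

Over a general base, the classical result is due to Koll\'ar~\cite{Kol}. It concerns very general cyclic covers whose branch divisor is of general type, which here means $\iota<d$. Our proof belongs instead to the theory of Hodge atoms of Katzarkov, Kontsevich, Pantev, and Yu~\cite{KKPY}, and rests on Iritani's blowup theorem~\cite{Iri}. The idea of obstructing rationality by the formal exponents of the quantum connection is due to Katzarkov and Kontsevich, and was carried out for cubic threefolds by Cai~\cite{Cai}; see also~\cite{GX}. Atoms have been applied to fourfolds in~\cite{KKPY,Gue,BFGMP}. Closest to our work are the papers~\cite{BGKM,ACGGKM} on complete intersections in toric and flag varieties. The first of them proves, for instance, that every smooth quartic fivefold is irrational.

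The new point is that we use no formula for the Gromov--Witten invariants of $Y$ and no classification of blowup centers. Invertibility of quantum multiplication by $c_1(Y)$ forces the relevant exponents of $X$ to be poles of $\Gamma(1+e\gamma)/\Gamma(1+d\gamma)$, whatever $Y$ is. To reach every smooth $X$ of even dimension, we also determine how quantum cohomology depends on the vanishing classes. This step uses the symmetric reduction of the associativity equations introduced by Hu~\cite{Hu}, and is modeled on his square root recursion.

\subsection*{Organization of the paper}
Section~\ref{sec-prelim} collects facts about quantum connections. In Section~\ref{sec-obstruction} we give a necessary condition for rationality. Section~\ref{sec-cohomology} describes the cohomology of $X$, and Section~\ref{sec-connection} its quantum connection. Theorem~\ref{main} is proved in Section~\ref{sec-proof}. The corollaries and further examples are in Section~\ref{sec-applications}.

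\subsection*{Conventions}
Varieties are defined over $\bC$, and cohomology has complex coefficients. A class in $\rH^{2k}$ has \emph{degree} $k$, and a class in $\rH^{p,q}$ has \emph{weight} $p-q$. Curve classes are taken modulo numerical equivalence.

\section{Preliminaries on quantum connections}\label{sec-prelim}

\subsection{The quantum connection}
Let $M$ be a smooth projective variety, and let $\Hdg(M)\subset\rH^*(M)$ be the span of the rational Hodge classes. Write $(-,-)$ for the Poincar\'e pairing and $\star$ for the big quantum product at $t=\sum t_i\phi_i$. Let $\mu$ be the operator $\deg-\frac12\dim M$, and let $\kappa$ be quantum multiplication by $c_1(M)+\sum(1-\deg\phi_i)t_i\phi_i$. The quantum connection is the flat connection
\[
\nabla=u\partial_u-u^{-1}\kappa+\mu,\qquad \nabla_a=\partial_a+u^{-1}a\star{}.
\]
It is compatible with the pairing $\langle a,b\rangle=(a(-u),b(u))$. We write $J_M=1+t/u+O(u^{-2})$ for the $J$-function and $S_M(t)a=u\partial_aJ_M$, so that $\partial_a\circ S_M=S_M\circ\nabla_a$.

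Let $R_M$ be the graded completion of the ring generated by the Novikov variables $Q^\beta$ and the coordinates of $t\in\Hdg(M)$. Over $R_M$, the connection preserves weights, as well as $\Hdg(M)$ and its orthogonal complement.

\subsection{Formal solutions}\label{sec-formal}
We use the formal theory of the operator $\nabla$ at $u=0$; see~\cite[Chapter~3]{vdPS}. A factorization of the characteristic polynomial of $\kappa$ into coprime factors lifts uniquely to a direct sum decomposition of the connection over power series in $u$.

Let $K$ be algebraically closed. A \emph{solution} of a $K[[u]]$-module with connection is a $K[[u]]$-linear map $y$ to the universal Picard--Vessiot extension of $K((u))$ such that $y\circ\nabla=u\partial_u\circ y$. The solutions form a $K$-vector space whose dimension is the rank. There is a basis in which each solution is an exponential $\exp(\rho)$, with $\rho$ a polynomial in a root of $u^{-1}$, times a series in powers of $u$ with coefficients polynomial in $\log u$. If $\kappa$ is nilpotent, then $\rho$ has a pole of order less than~$1$.

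\subsection{Blowups}
The following is Iritani's theorem~\cite[Theorems~1.1 and~5.18]{Iri}, restricted to Hodge classes. For its compatibility with Hodge structures see~\cite{KKPY}.

\begin{theorem}\label{blowup}
Let $\widetilde M$ be the blowup of $M$ along a connected smooth subvariety $W$ of codimension $c\ge2$. There is a domain $\widehat R\supset R_{\widetilde M}$, consisting of graded power series in the Novikov variables $Q$ of $M$ and in $\tilde t\in\Hdg(\widetilde M)$ over Laurent series in a root of a variable $\mathfrak q^{-1}$, with the following properties.
\begin{enumerate}
\item There is a change of variables $\tilde t\mapsto(t,\varsigma_1,\dots,\varsigma_{c-1})\in\Hdg(M)\oplus\Hdg(W)^{c-1}$ over $\widehat R$ with invertible Jacobian, such that $t=O(\mathfrak q^{-1})$ at $Q=\tilde t=0$.
\item Over $\widehat R[[u]]$, the quantum connection of $\widetilde M$ is isomorphic to the sum of the pullback of that of $M$ under $t$ and the pullbacks of that of $W$ under the $\varsigma_j$. Here the Novikov variables of $W$ are sent to monomials.
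\item This isomorphism preserves weights and Hodge classes.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{generic}
The map $R_M\to\widehat R$ is injective. The eigenvalues of $\kappa$ on the summand coming from $M$ differ from its eigenvalues on the other summands.
\end{lemma}

\begin{proof}
By (1), the derivations $\partial/\partial t_i$ extend to derivations of $\widehat R$ which kill $Q$, $\mathfrak q$, and the $\varsigma_j$. So the kernel is stable under them. Let $g=\sum g_\beta(t)Q^\beta$ be a nonzero element of the kernel, and take $\beta$ of least degree with $g_\beta\ne0$. After differentiating, we may assume $g_\beta(0)\ne0$. Then the coefficient of $Q^\beta$ in the image of $g$ at $\tilde t=0$ is $g_\beta(0)+O(\mathfrak q^{-1})$, a contradiction. The derivation along the unit class of $M$ sends the eigenvalues on the first summand to $1$, and the others to $0$.
\end{proof}

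\section{An obstruction to rationality}\label{sec-obstruction}

Let $M$ be smooth and projective of dimension $N\ge3$, and let $K\supset R_M$ be an algebraically closed field.

\begin{definition}
A \emph{point functional} with eigenvalue $\lambda\in K$ is a $K[[u]]$-linear map $\ell\colon\Hdg(M)\otimes K[[u]]\to K[[u]]$ such that
\begin{equation}\label{point}
\ell\circ\nabla=\Big(u\partial_u-\frac\lambda u-\frac{N-2}2\Big)\circ\ell,
\end{equation}
and such that $\ell|_{u=0}$ is a nonzero common eigenfunctional of the operators $a\star$, $a\in\Hdg(M)$.
\end{definition}

Since $a=a\star1$, the series $\ell(1)$ is a unit. Thus $y=\exp(\lambda/u)u^{1-N/2}\ell$ is a solution with
\begin{equation}\label{order-one}
y(1)=\exp(\lambda/u)\,u^{-N/2}\,(c\,u+O(u^2)),\qquad c\ne0.
\end{equation}
The lowest order term of~\eqref{point} shows that $\ell$ vanishes on any direct summand on which $\lambda$ is not an eigenvalue of $\kappa$.

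There are finitely many characters of $(\Hdg(M)\otimes K,\star)$. For each of them, the possible values of $\ell|_{u=0}$, together with $0$, form the intersection of a decreasing chain of linear subspaces, one for each order in $u$. Hence the existence of $\ell$ can be tested over any algebraically closed field containing the structure constants of $\star$ and the entries of $\kappa$.

\begin{proposition}\label{obstruction}
If $M$ is rational, then every eigenvalue of $\kappa$ on the weight $N-2$ part of $\rH^*(M)\otimes K$ is the eigenvalue of a point functional.
\end{proposition}

\begin{proof}
The assertion is empty for $\bP^N$. By weak factorization~\cite{AKMW}, it is enough to show that it holds for a blowup $\widetilde M$ along a connected smooth center $W$ if and only if it holds for $M$. Apply Theorem~\ref{blowup} and Lemma~\ref{generic}. A point functional on a summand extends by zero. A point functional on $\widetilde M$ whose eigenvalue comes from $M$ vanishes on the other summands. So it remains to consider eigenvalues on the weight $N-2$ part of $\rH^*(W)$.

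If this part is nonzero, then $\dim W=N-2$ and it equals $\rH^{N-2,0}(W)$. In particular $W$ is not uniruled. For $\beta\ne0$, the evaluation maps on the spaces of genus zero stable maps of class $\beta$ therefore factor through a proper closed subset of $W$. The class of a point and the classes in $\rH^{N-2,0}(W)$ restrict to zero on such a subset. So the invariants of class $\beta\neq0$ involving them vanish.

Let $\lambda$ be the $\rH^0$-component of $\varsigma_1$. It follows that $\kappa$ acts on $\rH^{N-2,0}(W)$ by $\lambda$, and that the projection $\ell$ to $\rH^0(W)$ is a character of the quantum product. We have $\ell\circ\kappa=\lambda\ell$ and $\ell\circ\mu=-\frac{N-2}2\ell$. Hence $\ell$ is a point functional.
\end{proof}

\section{The cohomology of a cyclic cover}\label{sec-cohomology}

\subsection{Setup and notation}
From now on $X$ and $Y$ are as in Theorem~\ref{main}. Let $f\colon X\to Y$ be the covering map or the inclusion, and let $H=c_1(\cO_Y(1))$. As the spectrum is simple, the quantum powers of $H$ span $\rH^*(Y)$. So $\rH^*(Y)$ is spanned by algebraic classes. There is an orthogonal decomposition
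\[
\rH^*(X)=A\oplus V,\qquad A=f^*\rH^*(Y),\quad V\subset\rH^N(X).
\]
In case (b) this follows from the Lefschetz theorems. In case (a) it follows from Artin vanishing on $Y\setminus Z$, applied to the nontrivial eigenspaces of the covering group.

\subsection{The vanishing cohomology}

\begin{lemma}\label{hodge}
We have $\rH^{N-1,1}(X)\ne0$.
\end{lemma}

\begin{proof}
By Wahl's theorem~\cite{Wahl}, $\rH^0(T_Y(-\iota))=0$ unless $(Y,\cO_Y(\iota))$ is a projective space with its hyperplane bundle.

In case (a), the sheaf $f_*\Omega_X^{N-1}$ has the summand $\Omega_Y^{N-1}(\log Z)(-d)\cong T_Y(-\log Z)(-\iota)$ by~\cite[Lemma~3.16]{EV}. So the cokernel of $\rH^0(T_Y(-\iota))\to\rH^0(\cO_Z(e-\iota))$ embeds in $\rH^{N-1,1}(X)$. The target is nonzero since $\iota<e$. In Wahl's exceptional case $e\geq N+1$, and the target has dimension larger than $N+1=h^0(T_Y(-1))$.

In case (b) we have $\iota\ge2$ by~\eqref{divisibility}, and $\rH^1(T_Y(-m))=\rH^{N,1}(Y)=0$. Hence $\rH^0(T_Y(-\iota)|_X)=0$. The normal sequence embeds $\rH^0(\cO_X(e-\iota))$ in $\rH^1(T_X(-\iota))=\rH^{N-1,1}(X)$.
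\end{proof}

\begin{lemma}\label{monodromy}
If $N$ is even, the Gromov--Witten invariants of $X$ are invariant under the orthogonal group $\mathrm O(V)$.
\end{lemma}

\begin{proof}
We claim $X$ lies in a family whose monodromy group is generated by the reflections in a single orbit of vanishing cycles spanning $V$. In case (b) this is classical. In case (a), use the smooth hypersurfaces
\[
z^n+a_1z^{n-1}+\dots+a_n=0,\qquad a_i\in\rH^0(\cO_Y(id)),
\]
in the total space of $\cO_Y(d)$. The linear system they span is very ample and contains an $n$-th Veronese system. So its discriminant is an irreducible hypersurface, and the general singular member has one node. As the coefficients range over an affine space, the monodromy is generated by conjugate Picard--Lefschetz reflections. The universal hypersurface is smooth and homotopy equivalent to $Y$. By the global invariant cycle theorem the invariant classes come from $Y$. So the vanishing cycles span $V$.

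By~\cite[4.4]{Del}, such a group is finite or Zariski dense in $\mathrm O(V)$. If it were finite, it would preserve the Hodge decomposition by the theorem of the fixed part. The vanishing cycles would then be Hodge classes, contrary to Lemma~\ref{hodge}. We conclude by deformation invariance.
\end{proof}

\section{The quantum connection of a cyclic cover}\label{sec-connection}

\subsection{The quantum Lefschetz theorem}
Choose Novikov parameters $\zeta^\beta\in\bC^\times$ at which the spectrum of $Y$ is simple and nonzero. On both $X$ and $Y$ put $Q^\beta=\zeta^\beta q^{H\cdot\beta}$. We give $u$ degree $1$, and give $q$ degree $m$ on $Y$ and degree $\iota$ on $X$. Set
\[
M_l(x,u)=\frac{\prod_{i=1}^{el}(ex+iu)}{\prod_{i=1}^{dl}(dx+iu)},\qquad
\mathsf T\Big(\sum_l q^la_l\Big)=\sum_l q^lM_l(H,u)f^*a_l .
\]
Then $M_l$ is a homogeneous polynomial of degree $(e-d)l$, and $\mathsf T$ preserves degrees.

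\begin{proposition}\label{lefschetz}
For $\tau\in\rH^*(Y)$ we have
\begin{equation}\label{mirror}
\mathsf T(J_Y(\tau))=S_X(\sigma(\tau))\,\Up(\tau),
\end{equation}
where $\sigma=f^*\tau+O(q)$ and $\Up=1+O(q)$ are homogeneous series in $q$ and $\tau$, with coefficients in $A$ and $A[u]$ respectively.
\end{proposition}

\begin{proof}
In case (b) this is the quantum Lefschetz theorem~\cite[Theorem~2]{CG}, combined with~\cite{KKP}; see~\cite[Section~2]{Iri11}.

In case (a), let $E$ and $E'$ be the bundles of sections of $\cO_Y(d)$ and $\cO_Y(e)$ on a space of genus zero stable maps to $Y$, and let $g$ be the equation of $Z$. The corresponding space for $X$, with its virtual class, is the zero locus of the section $z^n-g$ of $E'$ on the total space of $E$~\cite{KKP}. The zero loci of $z^n-sg$, $s\in\bC$, form a proper family. At $s=0$ the section is equivariant for the $\bC^\times$-action with weights $1$ and $n$ on $E$ and $E'$. By localization, the virtual class of $X$ pushes forward to the nonequivariant limit of $\mathrm e(E')/\mathrm e(E)$ times the virtual class of $Y$. So $A$, which is the invariant part of $\rH^*(X)$, carries the nonequivariant limit of a twisted theory of $Y$.

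The hypergeometric modification of $J_Y$ lies on the Lagrangian cone of the twisted theory by~\cite[Theorem~4.8]{CCIT}. (The proof there treats the line bundles one at a time, so each may be given its own multiplicative class.) This modification is polynomial in the equivariant parameter, with limit $\mathsf T(J_Y)$. Birkhoff factorization gives~\eqref{mirror}.
\end{proof}

By homogeneity $\Up(0)=1$ and $\sigma(0)=cq\cdot1$, where $c=0$ if $\iota>1$. Consider
\[
\cM_Y=\rH^*(Y)[q,u],\qquad \cM_X=A[q,u],
\]
with the operator $\vartheta=uq\partial_q+x$. Here $x$ is small quantum multiplication by $H$ on $Y$, and by $H+cq$ on $X$. By the divisor equation, $S_Y(0)$ and $S_X(\sigma(0))$ intertwine $\vartheta$ with $uq\partial_q+H\cup$. The formula
\[
\mathsf T(S_Y(0)\psi)=S_X(\sigma(0))\,\Up_\psi
\]
defines a degree preserving $\bC[u,\vartheta]$-linear map $\cM_Y\to\cM_X$, $\psi\mapsto\Up_\psi$, such that
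\begin{equation}\label{shift}
\Up_{q^l\psi}=q^lM_l(\vartheta,u)\Up_\psi .
\end{equation}
Indeed, $\Up_\phi$ for $\phi\in\rH^*(Y)$ is obtained by applying $u\partial_\phi$ to~\eqref{mirror}, and~\eqref{shift} follows from $M_{k+l}(x,u)=M_k(x,u)M_l(x+ku,u)$. Since $\Up_\phi$ is $f^*\phi$ plus a combination of classes of lower degree, the $\Up_\phi$ generate $\cM_X$ over $\bC[q,u]$.

We call $q=1$, $t=t^\circ:=c\cdot1$ the \emph{base point}. There $\kappa=\iota x$.

\subsection{The zero eigenvalue}
Let $A_0\subset A$ be the generalized kernel of $\kappa$ at the base point. Let $\cN\subset A[[u]]$ be the corresponding summand for $\nabla$.

\begin{lemma}\label{zero}
At the base point, $\kappa$ is nilpotent on $V$. If $N\ge6$ is even, then $\dim A_0\ge3$.
\end{lemma}

\begin{proof}
Let $r=\dim\rH^*(Y)$. By homogeneity and the assumption on the spectrum,
\[
\rH^*(Y)[q^{\pm1}]\cong\bC[x,q^{\pm1}]\Big/\prod_{j=1}^{r/m}(x^m-a_jq)
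\]
with the $a_j$ distinct and nonzero. At $u=0$, the map $\Up$ presents $A$ as a quotient of $\rH^*(Y)[q]$ on which $q$ acts as $Cx^{e-d}$ for a constant $C\ne0$. So $A/A_0$ is a quotient of $\bC[x]/\prod_j(x^\iota-Ca_j)$. Thus the nonzero eigenvalues of $\kappa$ on $A$ are simple, and there are at most $\iota r/m$ of them.

In a generalized eigenspace of $\kappa$ on $V$, choose $v,v'$ with $(v,v')\ne0$ and $v\star v=0$. For $N$ odd the last condition is automatic. For $N$ even take $v$ isotropic and use Lemma~\ref{monodromy}. Then $v\star v'$ is a nonzero nilpotent element of $A$ with the same generalized eigenvalue. This eigenvalue is not simple on $A$, so it is zero.

Let $N\geq 6$ be even. In case (a), $\iota<nd$ gives $\iota/m<2/3$, so $\dim A_0>r/3\ge7/3$. In case (b) we have $\iota/m<1/2$. Also $\dim A=r-b$ by hard Lefschetz, where $b$ is the largest Betti number of $Y$. As $\dim Y\ge7$ is odd, $r\ge2b+6$. Hence $\dim A_0>r/2-b\ge3$.
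\end{proof}

\subsection{Exponents}
Let $\Sigma$ be the set of positive integers not divisible by $n$ in case (a), and the set of all positive integers in case (b). The entire function
\[
\Phi(\gamma)=\Gamma(1+d\gamma)/\Gamma(1+e\gamma)
\]
has simple zeros at $-j/e$ for $j\in\Sigma$, and no other zeros. We extend solutions of $\cN$ by zero to $A[[u]]$.

\begin{proposition}\label{exponents}
Let $y$ be a solution of $\cN$, and let $\psi\in\cM_Y$ be homogeneous of degree $\delta$. Then there are constants $c_j$ such that
\[
y(\Up_\psi|_{q=1})=u^{\delta-N/2}\sum_{j\in\Sigma}c_j\,u^{\iota j/e}.
\]
\end{proposition}

\begin{proof}
The determinant of $x$ on $\rH^*(Y)[q]$ is nonzero, so $\cM_Y/(u,\vartheta)\cM_Y$ is finite dimensional. By the graded Nakayama lemma, $\cM_Y$ is a finitely generated $\bC[u,\vartheta]$-module. So is the submodule generated by the elements $q^i\psi$. This gives a relation
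\[
\sum_{i=0}^Rq^iP_i(\vartheta,u)\psi=0,\qquad P_R=1,
\]
with $P_i$ homogeneous of degree $m(R-i)$.

If $a\in\cM_X$ has degree $\delta$, then $\nabla a=(\delta-N/2-\iota u^{-1}\vartheta)a$. Put $w=u^{-\iota}$ and $\theta=w\partial_w$. The assignment
\begin{equation}\label{dictionary}
a\longmapsto g(a)=u^{N/2-\deg a}\,y(a|_{q=1})
\end{equation}
therefore converts $u,q,\vartheta$ into $1,w,\theta$. By~\eqref{shift}, the series $g=g(\Up_\psi)$ satisfies
\begin{equation}\label{ode}
\sum_{i=0}^Rw^iM_i(\theta,1)P_i(\theta,1)g=0.
\end{equation}

We may assume $y$ has a single exponential factor $\exp(\rho)$. Suppose $g\ne0$ and $\rho$ has a pole of order $\nu>0$. Then $\nu<1$, and $\theta$ lowers the order in $u$ by exactly $\nu$. The order of the $i$-th term of~\eqref{ode} exceeds that of the $R$-th term by at least $\iota(R-i)(1-\nu)$. So the $R$-th term cannot cancel, which is absurd.

Hence $g$ is a series of decreasing powers $w^\gamma$ with coefficients in $\bC[\log w]$, and we may apply $\Phi(\theta)$ to it termwise. Since $\Phi(\gamma+i)M_i(\gamma,1)=\Phi(\gamma)$, equation~\eqref{ode} becomes
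\[
\sum_{i=0}^R w^iP_i(\theta,1)\Phi(\theta)g=0 .
\]
As $P_R=1$, the series $\Phi(\theta)g$ has no leading term, so it is zero. The claim follows from the description of the zeros of $\Phi$.
\end{proof}

The smallest exponent allowed by the proposition does occur.

\begin{lemma}\label{first}
There is a solution $y_1$ of $\cN$ with values in $u^{\iota/e-N/2}\bC[[u]]$, such that $u^{N/2-\iota/e}y_1(1)$ is a unit.
\end{lemma}

\begin{proof}
First we show that $\psi\mapsto\Up_\psi$ is injective. If $\Up_\psi=0$, then $H\cup S_Y(0)\psi=0$. Take a nonzero homogeneous $\psi$ of least degree with the latter property. It is not divisible by $u$. Reduction modulo $q$ shows $\vartheta\psi=q\psi'$. Then $\psi'$ has the same property, and has smaller degree because $m\ge2$. So $\vartheta\psi=0$, and $x$ kills $\psi|_{u=0}\ne0$, a contradiction.

For the rest of the proof set $u=1$ in $\cM_X$ and $\cM_Y$, and put $\gamma=-1/e$. We have $1\notin(\vartheta-\gamma)\cM_Y$, since $x$ is injective and raises degrees. By~\eqref{shift}, every element of $\cM_X$ is carried into the image of $\cM_Y$ by a polynomial in $\vartheta$ with nonnegative roots. With injectivity, this gives $1\notin(\vartheta-\gamma)\cM_X$.

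Choose a linear form $\xi$ on $\cM_X$ with $\xi\circ\vartheta=\gamma\xi$ and $\xi(1)\ne0$. The operator $\vartheta$ is locally finite with integer eigenvalues on $\cM_X[q^{-1}]/\cM_X$. So $\xi$ extends to $\cM_X[q^{-1}]$ with the same property. For the same reason, given $l\ge1$, any $\psi\in\cM_Y$ can be written as $q^l\psi'+(\vartheta-\gamma-l)\psi''$. Hence
\[
\xi(q^{-l}\Up_\psi)=M_l(\gamma,1)\,\xi(\Up_{\psi'})=0.
\]
The map $g(a)=\sum_{l\in\bZ}\xi(q^la)w^{\gamma-l}$ converts $q,\vartheta$ into $w,\theta$, and sends each $\Up_\psi$ into $w^\gamma\bC[[w^{-1}]]$. By~\eqref{dictionary} it defines a solution $y_1$ with the stated values. Having no exponential factor, $y_1$ vanishes on the complement of $\cN$.
\end{proof}

\section{Proof of the main result}\label{sec-proof}

\subsection{Setup}
As $X$ is Fano, we may put $q=1$ and expand its big quantum product in powers of $t-t^\circ$. By the divisor equation, for $t\in\Hdg(X)$ this specialization is injective on the subring of $R_X$ generated by the structure constants and the entries of $\kappa$. So Proposition~\ref{obstruction} can be tested over an algebraic closure $K$ of the fraction field of the ring of formal functions on $\Hdg(X)$ at $t^\circ$.

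Let $T(t)=S_X(t^\circ)^{-1}S_X(t)$ be the parallel transport to the base point. It is a power series in $t-t^\circ$ with coefficients polynomial in $u^{-1}$. It preserves $\langle-,-\rangle$ and intertwines the operators $\nabla$ at $t$ and at $t^\circ$. For a solution $y$ at the base point, put $y_t=y\circ T(t)$.

\subsection{Strategy of the proof}
Consider the set
\[
\mathcal E=\{\iota j/e+l \mid j\in\Sigma,\ l\in\bZ_{\ge0}\}.
\]
Condition~\eqref{divisibility} says precisely that $1\notin\mathcal E$. We show that along $A$ the solutions $y_t$ only involve the exponents in $\mathcal E$. Then we find the additional exponents which appear along $V$. The exponent $1$ required by~\eqref{order-one} will not be among them.

\subsection{Ambient directions}
Let $\tau$ range over a graded subspace of $\rH^*(Y)$ which maps isomorphically to $A$, and let $\tau_0$ be its coordinate along $1$. We have $\partial_\phi\sigma(0)=\Up_\phi|_{u=0}$. So $t=\sigma(\tau)$ makes $\tau$ a system of formal coordinates on $A$ at $t^\circ$. By Hensel's lemma, $A_0$ extends to a factor $A_0(\tau)$ of the algebra $A[[\tau]]$, and $\cN$ extends to a summand $\cN(\tau)$ of the connection.

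\begin{lemma}\label{ambient}
For every solution $y$ of $\cN$ and every $a\in A[[\tau,u]]$ we have
\begin{equation}\label{values}
y_t(a)=\exp(\tau_0/u)\,u^{-N/2}\sum_{\alpha\in\mathcal E}c_\alpha(\tau)u^\alpha,\qquad c_\alpha\in\bC[[\tau]].
\end{equation}
Over the fraction field of $\bC[[\tau]]$, the algebra $A_0(\tau)$ is local, with character $a\mapsto\partial_a\tau_0$.
\end{lemma}

\begin{proof}
The variable $\tau_0$ only contributes the exponential factor. Let $\phi_1,\dots,\phi_k$ be homogeneous classes of positive degree. Then $u\partial_{\phi_1}\cdots u\partial_{\phi_k}J_Y|_{\tau=0}=S_Y(0)\psi$, where $\psi\in\cM_Y$ has degree $\sum\deg\phi_i\ge k$. By~\eqref{mirror},
\[
\partial_{\phi_1}\cdots\partial_{\phi_k}\,y_t(\Up(\tau))\big|_{\tau=0}=u^{-k}y(\Up_\psi).
\]
Proposition~\ref{exponents} now gives~\eqref{values} for $a=\Up(\tau)$. It follows for the sections $u\nabla_\phi\Up(\tau)$, because $y_t\circ\nabla_\phi=\partial_\phi\circ y_t$. These sections form a basis.

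Let $\deg\phi>0$. By~\eqref{values}, all series $\exp(-\tau_0/u)y_t$ have order at least $k-N/2$ on $(u\nabla_\phi)^k\cN(\tau)$. As the $y_t$ span the solutions of $\cN(\tau)$, this set lies in $u\cN(\tau)$ for large $k$. Thus $\partial_\phi\sigma$ is nilpotent in $A_0(\tau)$. These elements and $1$ span $A_0(\tau)$, which proves the last claim.
\end{proof}

\subsection{Vanishing directions}
In this subsection, assume that $N\ge6$ is even and that $V$ contains a nonzero Hodge class. Then $\dim V\ge3$ by Lemma~\ref{hodge}. We let $t$ range over all of $A\oplus V$. At the base point $\kappa$ and $\mu$ vanish on $V$, by Lemmas~\ref{monodromy} and~\ref{zero}. So the solutions of $\cN\oplus V[[u]]$ are spanned by those of $\cN$ and by the linear forms on $V$.

\begin{proposition}\label{vanishing}
There is a formal function $x_0(t)$ such that for every solution $y$ of $\cN\oplus V[[u]]$, the values of $y_t$ have the form $\exp(x_0/u)u^{-N/2}\sum c_\alpha(t)u^\alpha$, with $\alpha$ in
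\[
\mathcal E'=\mathcal E\ \cup\ (N-2-\iota/e+\bZ_{\ge0})\ \cup\ (N/2-1+\bZ_{\ge0}).
\]
\end{proposition}

\begin{proof}
Let $L_t$ be the image of $\rH^*(X)[[t-t^\circ,u]]$ under $T(t)$. We will find explicit generators of $L_t$.

\medskip\noindent\textbf{Step 1.}
With $y_1$ as in Lemma~\ref{first}, define $p\in A[[u]]$ by $\langle p,-\rangle=u^{N/2-\iota/e}y_1$. Normalize it by $(p|_{u=0},1)=1$. Then
\begin{equation}\label{p}
\nabla p=(N/2-\iota/e)\,p .
\end{equation}
The even power series $\langle p,p\rangle$ is therefore a multiple of $u^{N-2\iota/e}$. Since $0<\iota<e$, it is zero.

Let $t\in A$. By Lemma~\ref{ambient} and the self-duality of $L_t$, we have $\exp(\tau_0/u)p\in L_t$. By Lemma~\ref{monodromy}, $A$ acts on $V$ through a character. By Lemma~\ref{zero}, this is the character of $A_0(\tau)$. So $T(t)v=\exp(\tau_0/u)v$ for $v\in V$.

\medskip\noindent\textbf{Step 2.}
We pass to flat coordinates adapted to $p$. Complete $p$ to a hyperbolic pair in $A[[u]]$, and choose an orthonormal basis of the orthogonal complement. The $\bC$-span $A'$ of these vectors maps isomorphically to $A$, and $\langle-,-\rangle$ is constant on it. Let $1'\in A'$ be the lift of $1$, and put $U=u^{-1}(A'\oplus V)[u^{-1}]$.

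We apply the standard construction of a Frobenius structure from an opposite subspace~\cite{Bar}. There is a unique element
\[
J'=1'+u^{-1}(\mathbf x+\mathbf v)+O(u^{-2})\in L_t\cap(1'+U).
\]
The components $\mathbf x\in A'$ and $\mathbf v\in V$ are formal coordinates. The derivatives $u\partial_aJ'\in L_t\cap(a+U)$ generate $L_t$, and
\begin{equation}\label{J}
u^2\partial_a\partial_bJ'=u\partial_{a\star b}J',\qquad \langle a\star b,c\rangle=\partial_a\partial_b\partial_cF
\end{equation}
for a power series $F$. Here the product $\star$ on vector fields is the original one. The construction is $\mathrm O(V)$-equivariant, so $F=F(\mathbf x,s)$ with $s=\frac12\langle\mathbf v,\mathbf v\rangle$.

By Step 1, along $\mathbf v=0$ we have $u\partial_pJ'=\exp(\tau_0/u)p$ and $u\partial_vJ'=\exp(\tau_0/u)v$. So for $a\in A'$ we have $a\star p=(\partial_a\tau_0)p$ and $a\star v=(\partial_a\tau_0)v$ there. Pairing the first identity with $1'$ shows that $\tau_0$ agrees on this locus with the linear function $x_0=\langle p,\mathbf x\rangle$. The second shows that, after changing $F$ by a multiple of $s$, the function $h=\partial_sF$ equals $x_0$ at $s=0$.

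\medskip\noindent\textbf{Step 3.}
We claim $h=x_0$ identically. Over an extension of the fraction field, choose orthonormal $v,v'\in V$ orthogonal to $\mathbf v$. From~\eqref{J} we get $v\star v=v'\star v'=\grad h$, $v\star v'=0$, and $a\star v=h_av$ for $a\in A'$, where subscripts denote derivatives. By associativity, $\grad h$ is isotropic and $\partial_{a\star b}h=h_ah_b$. If $g^{ij}$ is the inverse of the pairing on $A'$, these identities read
\begin{align}
\label{eikonal}\sum g^{ij}h_ih_j+2sh_s^2&=0,\\
\label{character}\sum F_{abi}\,g^{ij}h_j+2sh_{ab}h_s&=h_ah_b .
\end{align}

Suppose $h=x_0+\eta$, where $\eta=\varphi(\mathbf x)s^l+O(s^{l+1})$ with $l\ge1$ and $\varphi\ne0$. Since $\grad x_0=p$ is isotropic, \eqref{eikonal} gives
\begin{equation}\label{square}
\eta_p=-l^2\varphi^2s^{2l-1}+O(s^{2l}).
\end{equation}
Let $a,b$ be orthogonal to $p$, with coefficients in the fraction field of $\bC[[\mathbf x]]$. We extend the notation for derivatives multilinearly. At $s=0$ we have $F_{abp}=\langle a\star p,b\rangle=0$. So $F_{abp}=O(s^{2l})$ by~\eqref{square}. Moreover $F_{abi}=F_{abi}|_{s=0}+O(s^{l+1})$, while $sh_{ab}h_s$ and $h_ah_b$ are $O(s^{2l})$. Writing $\star_0$ for the product at $\mathbf v=0$, we conclude from~\eqref{character} that
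\[
\eta_{a\star_0b}=O(s^{2l}).
\]
By Lemmas~\ref{zero} and~\ref{ambient}, $p$ spans the socle of a local Gorenstein algebra of dimension at least $3$, whose maximal ideal is orthogonal to $p$. The socle of such an algebra lies in the square of the maximal ideal. So $p$ is a sum of products $a\star_0b$ as above. This gives $\eta_p=O(s^{2l})$, contradicting~\eqref{square}.

\medskip\noindent\textbf{Step 4.}
Thus $F=F(\mathbf x,0)+x_0s$. Direct substitution shows that the solution of~\eqref{J} is
\[
J'(\mathbf x,\mathbf v)=J'(\mathbf x,0)+\exp(x_0/u)\big(u^{-1}\mathbf v+u^{-2}s\,p\big).
\]
Apply $y$ to the generators $u\partial_aJ'$ of $L_t$. The first term contributes exponents in $\mathcal E$, by Lemma~\ref{ambient}. The second contributes exponents in $N/2-1+\bZ_{\ge0}$, as $y$ is constant on $V$. By~\eqref{p}, $y(p)$ is a multiple of $u^{N/2-\iota/e}$. So the third contributes exponents in $N-2-\iota/e+\bZ_{\ge0}$.
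\end{proof}

\subsection{The final argument}
Suppose $X$ is rational. By Lemma~\ref{hodge} and Proposition~\ref{obstruction}, there is a point functional $\ell$ over $K$ whose eigenvalue $\lambda$ occurs in weight $N-2$. By Lemma~\ref{zero}, $\lambda$ is one of the eigenvalues of $\kappa$ which specialize to zero at the base point. So $\ell$ factors through the summand $\mathcal H$ of the connection given by these eigenvalues.

Assume first that $V$ contains no nonzero Hodge class. This holds if $N$ is odd, and by assumption if $N=4$. Then $\Hdg(X)=A$ and $\mathcal H=\cN(\tau)$. As $y$ runs through a basis of solutions of $\cN$, the $y_t$ restrict to a basis of solutions of $\mathcal H$ over $K$, because their determinant is nonzero at the base point. Evaluate on the component of $1$ in $\mathcal H$. We find that the series~\eqref{order-one} is a $K$-linear combination of series of the form~\eqref{values}. This is impossible since $1\notin\mathcal E$.

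Otherwise $N\ge6$ is even. Extend $\ell$ by zero on the orthogonal complement of $\Hdg(X)$. Now repeat the argument with the solutions of Proposition~\ref{vanishing}, restricted to $t\in\Hdg(X)$. We have $1\notin\mathcal E'$, because $\iota/e\notin\bZ$ and $N/2-1\ge2$. This contradiction proves Theorem~\ref{main}. \qed

\section{Applications}\label{sec-applications}

\subsection{Calabi--Yau branch divisors}
Corollary~\ref{cor-cy} is the case $\cO_Y(1)=L$, $m=e=n$, $d=\iota=1$ of Theorem~\ref{main}.

To find suitable $Y$, suppose its small quantum cohomology over the Novikov field is semisimple and generated by divisors. Let $\lambda_\chi$ be the eigenvalue of $\kappa$ attached to a character $\chi$. By flatness, the derivative of $\lambda_\chi$ along a divisor class $D$ is $\chi(D)$. So the $\lambda_\chi$ are distinct, and they are nonzero unless $\chi$ kills all divisors.

These hypotheses hold for toric Fano varieties~\cite{OT} and for complete flag varieties $G/B$~\cite{Kim,Kos}. In the first case the toric divisors are invertible. In the second, the quadratic Toda relation equates a quadratic expression in divisors with a nonzero linear form in the Novikov variables. So both have simple nonzero spectrum. We conclude that in dimensions three and at least five, all smooth cyclic covers of toric Fano varieties, and all smooth double covers of $G/B$, ramified over an anticanonical divisor are irrational.

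\subsection{Special Gushel--Mukai threefolds}
Let $Y$ be the quintic del Pezzo threefold. Quantum multiplication by $H$ has characteristic polynomial $x^4-11qx^2-q^2$; see~\cite{BM}. Its roots are simple and nonzero. Hence every smooth special Gushel--Mukai threefold is irrational. For $Y=\bP^3$ we recover Voisin's theorem on quartic double solids~\cite{Voi}. These are the two families of threefolds for which~\cite{KP} identifies the equivariant category of $\cA_X$ with the derived category of a K3 surface.

\subsection{Grassmannians}
At $q=1$, the eigenvalues of quantum multiplication by $H$ on $\G(k,m)$ are the sums of $k$ distinct $m$-th roots of $(-1)^{k+1}$; see~\cite{Rie}. They are distinct and nonzero if $m$ is prime, and also if $k=2$ and $m$ is odd.

Let $m=p\geq5$ be prime, and let $X$ be a smooth hypersurface of degree $e$ with $p/2<e\le p-2$. Then $N=k(p-k)-1$ is odd, and $\iota=p-e\ge2$ is coprime to $e$. So Theorem~\ref{main} applies. For $e\ge p$ the canonical class is effective. This proves Corollary~\ref{cor-gr}.

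Likewise, let $X$ be a smooth degree $n$ cyclic cover of $\G(k,p)$, $2\le k\le p-2$, with $0<\iota<nd$. Then $\iota=p-(n-1)d$ is coprime to $d$. So $X$ is irrational whenever $\iota=1$ or $\iota$ does not divide $n$.

\begin{thebibliography}{99}

\bibitem{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki, and J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem{ACGGKM} B.~Alexeev, L.~F. Cavenaghi, G.~Galindo, B.~Georgiev, L.~Katzarkov, and P.~A. Muniz Martins, \emph{On the atomic decomposition of complete intersection in flag varieties}, arXiv:2609.21914.

\bibitem{Bar} S.~Barannikov, \emph{Quantum periods, I. Semi-infinite variations of Hodge structures}, Int. Math. Res. Not. (2001).

\bibitem{BM} A.~Bayer and Yu.~Manin, \emph{(Semi)simple exercises in quantum cohomology}, The Fano Conference, Turin, 2004.

\bibitem{BFGMP} V.~Benedetti, A.~Fay, J.~Gu\'er\'e, L.~Manivel, and N.~Perrin, \emph{An atomic criterion for irrationality without quantum computations}, arXiv:2607.26718.

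\bibitem{BGKM} M.~Brockhof, G.~Galindo, L.~Katzarkov, and P.~A. Muniz Martins, \emph{On the atomic decomposition of complete intersections in toric varieties}, arXiv:2611.16068.

\bibitem{Cai} J.~Cai, \emph{The cubic threefold is symplectically irrational}, preprint, 2026.

\bibitem{CCIT} T.~Coates, A.~Corti, H.~Iritani, and H.-H. Tseng, \emph{Computing genus-zero twisted Gromov--Witten invariants}, Duke Math. J. \textbf{147} (2009).

\bibitem{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. \textbf{165} (2007).

\bibitem{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem{GX} T.~Gong and S.~Xu, \emph{Irrationality of the first stabilization of a complex smooth cubic threefold}, arXiv:2609.21642.

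\bibitem{Gue} J.~Gu\'er\'e, \emph{On the irrationality of cubic fourfolds}, arXiv:2603.04518.

\bibitem{Hu} X.~Hu, \emph{Big quantum cohomology of Fano complete intersections}, arXiv:1501.03683.

\bibitem{Iri11} H.~Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier \textbf{61} (2011).

\bibitem{Iri} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, and T.~Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{Kim} B.~Kim, \emph{Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. \textbf{149} (1999).

\bibitem{KKP} B.~Kim, A.~Kresch, and T.~Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra \textbf{179} (2003).

\bibitem{Kol} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995).

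\bibitem{Kos} B.~Kostant, \emph{Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$}, Selecta Math. \textbf{2} (1996).

\bibitem{K} A.~Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau categories}, J. Reine Angew. Math. \textbf{753} (2019).

\bibitem{KP} A.~Kuznetsov and A.~Perry, \emph{Derived categories of cyclic covers and their branch divisors}, Selecta Math. \textbf{23} (2017).

\bibitem{KP2} A.~Kuznetsov and A.~Perry, \emph{Serre functors and dimensions of residual categories}, arXiv:2109.02026.

\bibitem{KS} A.~Kuznetsov and M.~Smirnov, \emph{On residual categories for Grassmannians}, Proc. Lond. Math. Soc. \textbf{120} (2020).

\bibitem{OT} Y.~Ostrover and I.~Tyomkin, \emph{On the quantum homology algebra of toric Fano manifolds}, Selecta Math. \textbf{15} (2009).

\bibitem{vdPS} M.~van der Put and M.~Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

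\bibitem{Rie} K.~Rietsch, \emph{Quantum cohomology rings of Grassmannians and total positivity}, Duke Math. J. \textbf{110} (2001).

\bibitem{Voi} C.~Voisin, \emph{Sur la jacobienne interm\'ediaire du double solide d'indice deux}, Duke Math. J. \textbf{57} (1988).

\bibitem{Wahl} J.~Wahl, \emph{A cohomological characterization of $\bP^n$}, Invent. Math. \textbf{72} (1983).

\end{thebibliography}

\end{document}
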